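# Optimal rates in the almost sure invariance principle for endomorphisms of $\mathbb P^k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be any holomorphic endomorphism of $\mathbb P^k$ of degree at least 2, with its measure of maximal entropy. We prove the almost sure invariance principle with error $O(\log n)$ for Hölder and bounded d.s.h. observables. For Dupont's singular observables and all d.s.h. observables we obtain the error $O(\log^2n)$. Both rates are optimal. The proof also gives the rate $O(\log n)$ for the doubling map, as conjectured by Cuny, Dedecker, Korepanov and Merlevède.

## 1. Introduction

Let $f$ be a holomorphic endomorphism of $\mathbb P^k$ of degree $d\ge2$, and let $\mu$ be its measure of maximal entropy. For a centered real observable $\psi$ put
$$S_n\psi=\sum_{j=0}^{n-1}\psi\circ f^j,\qquad \sigma=\lim_n n^{-1/2}\|S_n\psi\|_2 .$$
The *almost sure invariance principle* (ASIP) holds with rate $O(r_n)$ if, on an extension of the probability space, there is a standard Brownian motion $W$ with $S_n\psi-\sigma W(n)=O(r_n)$ a.s.

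Normalize the Fubini–Study metric to have diameter less than 1. Dupont's class $\mathcal U$ consists of the functions $\psi$ such that $e^\psi$ is Hölder, $N_\psi=\{\psi=-\infty\}$ is a proper algebraic set, and $\psi\ge\rho\log\operatorname{dist}(\cdot,N_\psi)$ for some $\rho>0$. It contains the Hölder functions (the case $N_\psi=\emptyset$) and $\log\operatorname{Jac}f$.

### Previous results

- Dupont [Du] proved the ASIP for $\mathcal U$ with rate $o(n^{1/2-\gamma})$ for some $\gamma>0$, by coding $(f,\mu)$ with a Bernoulli shift.
- Bianchi and Dinh [BD] obtained $o(n^{1/4+\varepsilon})$ for Hölder observables, for generic $f$ and a class of equilibrium states.
- Building on Berkes, Liu and Wu [BLW], Cuny, Dedecker, Korepanov and Merlevède [CDKM] obtained $O(\log^2n)$ for nonuniformly expanding maps with exponential tails. They conjectured $O(\log n)$, in particular for the doubling map.
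- For functions of an i.i.d. sequence with exponentially decaying dependence, Cuny, Dedecker and Merlevède [CDM] obtained $O(\log^2n)$ in the bounded case and $O(\log^3n)$ under an exponential moment. Up to time reversal, Dupont's coding produces such sequences. To my knowledge these are the best rates previously available for our problem.

The rate $O(\log n)$ is known for i.i.d. variables with an exponential moment [KMT], and for bounded functionals of geometrically ergodic Markov chains [MR].

### New results

Let $\mathcal A$ be the space of real functions $\psi$ with the following two properties.

1. $e^{a|\psi|}\in L^1(\mu)$ for some $a>0$.
2. There are $h\in(0,1]$ and $C,\alpha>0$ such that, for every $\varepsilon\in(0,1)$, some function $\psi_\varepsilon$ has $h$-Hölder seminorm at most $C\varepsilon^{-C}$ and satisfies $\|\psi-\psi_\varepsilon\|_{L^1(\mu)}\le C\varepsilon^\alpha$.

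**Theorem 1.** *The space $\mathcal A$ contains $\mathcal U$ and all d.s.h. functions (differences of quasi-plurisubharmonic functions). For centered $\psi\in\mathcal A$ the limit $\sigma$ exists. Assume $\sigma>0$.*

*(a) The ASIP holds with rate $O(\log^2n)$.*

*(b) If $\psi$ is bounded, for instance Hölder, the ASIP holds with rate $O(\log n)$.*

*(c) If $\psi$ is bounded, every coupling with a Brownian motion satisfies $\limsup_n|S_n\psi-\sigma W(n)|/\log n>0$ a.s.*

*(d) For every $f$ there is a centered quasi-p.s.h. $\psi\in\mathcal U$ with $\sigma>0$ such that every coupling satisfies $\limsup_n|S_n\psi-\sigma W(n)|/\log^2n>0$ a.s.*

The upper bounds come from a general result, which improves each of the two rates quoted from [CDM] by a factor $\log n$.

**Theorem 2.** *Let $(\xi_j)_{j\in\mathbb Z}$ be i.i.d., and let $X_j=F((\xi_{j+i})_{i\in\mathbb Z})$ be real and centered. Put $X_{j,n}=\mathbb E[X_j\mid\xi_{j-n},\dots,\xi_{j+n}]$. Assume that, for some $a,\gamma,C>0$,*
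$$\mathbb Ee^{a|X_0|}<\infty,\qquad \mathbb E|X_0-X_{0,n}|\le Ce^{-\gamma n},\tag{1.1}$$
*and that $\sigma^2=\sum_{j\in\mathbb Z}\mathbb E X_0X_j>0$. Then $X_1+\dots+X_n$ satisfies the ASIP with rate $O(\log^2n)$. If $X_0$ is bounded, the rate is $O(\log n)$.*

Taking the $\xi_j$ to be binary digits proves the conjecture of [CDKM] for the doubling map. The method also applies in the presence of a spectral gap.

**Theorem 3.** *Let $T$ preserve a probability measure $\nu$ on a standard Borel space, with transfer operator $\mathcal L$. Let $\psi$ be real, bounded and centered, with $\sigma>0$. Let $\mathcal B\ni1$ be a Banach space of functions with $\|\cdot\|_{L^1(\nu)}\le C\|\cdot\|_{\mathcal B}$. Assume that $\mathcal L_zg=\mathcal L(e^{z\psi}g)$ is a holomorphic family of bounded operators on $\mathcal B$ near $z=0$, and that $\|\mathcal L^ng-\int g\,d\nu\|_{\mathcal B}\le Ce^{-cn}\|g\|_{\mathcal B}$. Then the ASIP holds with rate $O(\log n)$.*

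Bianchi and Dinh establish this spectral gap and analyticity for their equilibrium states and Hölder observables [BD, Theorem 1.2 and Section 5]. Their rate $o(n^{1/4+\varepsilon})$ therefore also improves to $O(\log n)$.

### Method

We observe the partial sums at multiples of $2m$, where $m\asymp\log n$. To each observed *position* we add an independent, almost band-limited noise, which does not accumulate. The main step, in Section 3, shows that the resulting vector is exponentially close in total variation to noisy observations of a random walk with smooth i.i.d. steps. Only frequencies near zero enter, so no non-lattice condition is needed.

The other ingredients adapt known ideas: the dyadic quantile construction of [KMT], Lindeberg's replacement scheme, finite-range truncation as in [BLW], and polymer expansions as in [KP]. Band-limited smoothing was used for the ASIP by Gouëzel [G].

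Throughout, $C,c$ are positive constants that may change from line to line. Couplings are glued by disintegration and realized with auxiliary independent uniform variables.

## 2. Strong approximation for almost band-limited laws

In Sections 2 and 3, all constants and the meaning of "large" depend only on a parameter $K\ge1$, unless indicated otherwise.

Let $D\in\{1,2\}$. Call $\lambda$ *$K$-admissible* if it is holomorphic on $\{z\in\mathbb C^D:|z|_\infty<1/K\}$, is real at real points, and satisfies
$$|\lambda|\le K,\qquad\lambda(0)=0,\qquad\nabla\lambda(0)=0,\qquad\nabla^2\lambda(0)\ge K^{-1}\mathrm{Id}.$$
By Cauchy's estimates and Taylor's formula, there is $\delta=\delta(K)\le1/(12K)$ such that, for real $h,\theta$ with $|h|_\infty\le\delta$ and $|\theta|_\infty\le5\delta$,
$$\nabla^2\lambda(h)\ge\frac{\mathrm{Id}}{2K},\qquad\operatorname{Re}\lambda(h+i\theta)\le\lambda(h)-\frac{|\theta|^2}{4K}.\tag{2.1}$$

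Fix an even smooth function $\kappa_2:\mathbb R^2\to[0,1]$, equal to 1 on $[-\delta,\delta]^2$ and supported in $[-2\delta,2\delta]^2$. Put $\kappa_1(\theta)=\kappa_2(\theta,\theta)$ and
$$p_t(x)=(2\pi)^{-D}\int\kappa_D(\theta)\,e^{t\lambda(i\theta)-i\theta\cdot x}\,d\theta .$$
This is a real Schwartz function with integral 1.

For small real $u$, let $h(u)$ be the solution near 0 of $\nabla\lambda(h)=u$, and put $\lambda^*(u)=h(u)\cdot u-\lambda(h(u))$. Then $\lambda^*$ and its gradient vanish at 0, its Hessian there is $(\nabla^2\lambda(0))^{-1}$, and its third derivatives are bounded near 0.

**Lemma 2.1.** *There is $\varepsilon_1>0$ such that, for large $t$ and $|x|\le\varepsilon_1t$,*
$$p_t(x)=\frac{e^{-t\lambda^*(x/t)}\,(1+O(t^{-1/2}))}{(2\pi t)^{D/2}\sqrt{\det\nabla^2\lambda(h(x/t))}}.\tag{2.2}$$
*Moreover, for each $\varepsilon>0$,*
$$\int_{|x|>\varepsilon t}(1+|x|)\,|p_t(x)|\,dx\le C_\varepsilon e^{-c_\varepsilon t}.\tag{2.3}$$

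*Proof.* Put $b=\delta^2/(8K)$. Restrict the integral to $[-\delta,\delta]^D$, and shift the contours, one variable at a time, to real part $h$ with $|h|_\infty\le\delta$. On every discarded or connecting piece we have $|\theta|\ge\delta$. So (2.1) gives
$$p_t(x)=(2\pi)^{-D}\int_{[-\delta,\delta]^D}e^{t\lambda(h+i\theta)-(h+i\theta)\cdot x}\,d\theta+O\Big(e^{-2bt}\max_{h'}e^{t\lambda(h')-h'\cdot x}\Big),$$
where $h'$ ranges over the box with opposite corners $0$ and $h$.

For (2.2), take $h=h(x/t)$. If $\varepsilon_1$ is small, the error term is $O(e^{-bt})$ and $\lambda^*(x/t)\le b/2$. By (2.1) and Taylor's formula, the integrand equals
$$e^{-t\lambda^*(x/t)}\Big(e^{-t\,\theta\cdot\nabla^2\lambda(h)\theta/2}+O\big(t|\theta|^3e^{-t|\theta|^2/(4K)}\big)\Big).$$
Integration gives (2.2).

For $|x|>\varepsilon t$, take $h=\eta x/|x|$ with $\eta>0$ small. Since $h'\cdot x\ge0$,
$$|p_t(x)|\le Ce^{C\eta^2t}(e^{-\eta\varepsilon t}+e^{-2bt})\le Ce^{-c_\varepsilon t}.$$
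Integration by parts in the definition of $p_t$ gives $|p_t(x)|\le Ct^5|x|^{-5}$. The geometric mean of these two bounds, with weights $1/5$ and $4/5$, gives (2.3). ∎

Define the probability density $\bar p_t=|p_t|/\|p_t\|_1$. By Lemma 2.1 the negative part of $p_t$ has exponentially small mass, so
$$\|\bar p_t-p_t\|_1\le Ce^{-ct}.\tag{2.4}$$
When $D=1$, the Fourier transform of $p_t*p_t-p_{2t}$ is $(\kappa_1^2-\kappa_1)e^{2t\lambda(i\theta)}$. It has fixed compact support and is exponentially small in $C^2$. Hence
$$\|\bar p_t*\bar p_t-\bar p_{2t}\|_1\le Ce^{-ct}.\tag{2.5}$$

Let $\phi$ be the standard normal density, and let $\bar\Phi(y)=\int_y^\infty\phi$.

**Lemma 2.2.** *There are absolute constants $\varepsilon_0,R_0,C>0$ with the following property. Let $R\ge R_0$ and $1\le a\le R$. Let $\gamma\phi e^r1_{[-R,R]}$ be a probability density, where $\gamma$ is a constant and*
$$|r(y)|\le\varepsilon_0R^{-1}(a+|y|)(1+|y|)^2 .$$
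*Then the increasing map $Q$ carrying $N(0,1)$ to this law satisfies, for all $z$,*
$$|Q(z)-z|\le CR^{-1}(a^2+z^2),\qquad|Q(z)|\le C(1+|z|).$$

*Proof.* On $[0,R]$ put $M(y)=\varepsilon_0R^{-1}(20a+y)(20+y)^2$ and $\vartheta=2M'\bar\Phi/\phi$. We have $M'\le3M/(20+y)$ and $\bar\Phi/\phi\le2/(1+y)$. Thus $\vartheta\le0.6M$, and $\vartheta\le1/2$ if $\varepsilon_0$ is small. It follows that $1+\vartheta\le e^M$ and $1-\vartheta\ge e^{-M}$, so
$$-(\bar\Phi e^{-2M})'=\phi e^{-2M}(1+\vartheta)\le\phi e^r\le\phi e^{2M}(1-\vartheta)=-(\bar\Phi e^{2M})'.$$
Let $0\le y\le R/2$. If $R_0$ is large in terms of $\varepsilon_0$, then $1-\bar\Phi(R)/\bar\Phi(y)\ge e^{-M(y)}$. Integration gives
$$e^{-3M(y)}\bar\Phi(y)\le\int_y^R\phi e^r\le e^{2M(y)}\bar\Phi(y).$$
The left tail obeys the same bounds, and taking $y=0$ gives $|\log\gamma|\le3M(0)$. Therefore $z=Q^{-1}(y)$ satisfies
$$|\log\bar\Phi(z)-\log\bar\Phi(y)|\le6M(y)\le C\varepsilon_0(1+y)^2.$$
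On the interval $|u-y|\le(1+y)/2$ we have $-(\log\bar\Phi)'(u)\ge c(1+y)$. For small $\varepsilon_0$ we conclude that
$$|z-y|\le\min\{(1+y)/2,\ CR^{-1}(a+y)(1+y)\}.$$
Together with the symmetric argument, this proves the lemma for $|z|\le R/5$. For $|z|>R/5$, both bounds follow from $|Q|\le R$. ∎

**Lemma 2.3.** *Let $D=1$, $v=\lambda''(0)$ and $N=2^J$, and let $t$ be large. One can couple i.i.d. variables $\zeta_1,\dots,\zeta_N$ of density $\bar p_t$ with a Brownian motion $W$ so that*
$$\Pr\Big(\max_{l\le N}|\zeta_1+\dots+\zeta_l-\sqrt v\,W(lt)|>C(J+t)\Big)\le CNe^{-ct}.$$

*Proof. Construction.* Divide $[0,Nt]$ dyadically down to intervals of length $t$, called leaves. For an interval $\Delta$ of length $2\tau$ with halves $\Delta',\Delta''$, put $Z_\Delta=(W(\Delta')-W(\Delta''))/\sqrt{2\tau}$, where $W(\Delta')$ denotes the increment over $\Delta'$. These variables and $Z_*=W(Nt)/\sqrt{Nt}$ are independent standard normals.

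Fix a small $\varepsilon>0$. Assign to $[0,Nt]$ the increasing function $s_*$ of $Z_*$ whose law is $\bar p_{Nt}$ conditioned on $[-\varepsilon Nt,\varepsilon Nt]$. Suppose $\Delta$ has length $2\tau$ and has been assigned the value $s=s_\Delta$. If $|s|\le\varepsilon\tau$, let $x_\Delta$ be the increasing function of $Z_\Delta$ with density proportional to
$$p_\tau(s/2+x)\,p_\tau(s/2-x)\,1_{|x|\le\varepsilon\tau}.\tag{2.6}$$
Otherwise let $x_\Delta=\sqrt{v\tau/2}\,Z_\Delta$. Assign $s/2+x_\Delta$ to $\Delta'$ and $s/2-x_\Delta$ to $\Delta''$.

*The law of the leaves.* Under $\bar p_\tau\otimes\bar p_\tau$, (2.6) is the conditional law of the half-difference $x$, given the sum $s$ and the event $|x|\le\varepsilon\tau$. By (2.3) and (2.5), splitting a value of law $\bar p_{2\tau}$ therefore gives a pair within $Ce^{-c\tau}$ of $\bar p_\tau\otimes\bar p_\tau$ in total variation. Proceeding level by level, the law of the leaf values is within $CNe^{-ct}$ of $\bar p_t^{\otimes N}$. It suffices to prove the estimate for the leaf values.

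*The error.* By (2.2), the logarithm of (2.6) on its support is
$$\text{const}-\frac{x^2}{v\tau}+O\Big(\frac{(|s|+|x|)x^2}{\tau^2}+\frac{|s|+|x|}{\tau}+\tau^{-1/2}\Big),$$
with an implied constant independent of $\varepsilon$. Put
$$y=\frac{x}{\sqrt{v\tau/2}},\qquad R=\varepsilon\sqrt{2\tau/v},\qquad a=\max\Big(1,\frac{|s|}{\sqrt{v\tau/2}}\Big).$$
The error term is then $O(\varepsilon R^{-1}(a+|y|)(1+|y|)^2)$. For small $\varepsilon$, Lemma 2.2 gives
$$|x_\Delta-\sqrt{v\tau/2}\,Z_\Delta|\le C(1+Z_\Delta^2+s_\Delta^2/\tau),\qquad|x_\Delta|\le C\sqrt\tau(1+|Z_\Delta|).\tag{2.7}$$
These bounds are trivial when $|s|>\varepsilon\tau$. In the same way,
$$|s_*-\sqrt v\,W(Nt)|\le C(1+Z_*^2),\qquad |s_*|\le C\sqrt{Nt}\,(1+|Z_*|).$$

Let $\Delta_0\supset\dots\supset\Delta_{J-1}$ be the ancestors of the $l$-th leaf, and put $b_j=|s_{\Delta_j}|/\sqrt{|\Delta_j|}$. By (2.7), $b_{j+1}\le b_j/\sqrt2+C(1+|Z_{\Delta_j}|)$. Hence
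$$\sum_j b_j^2\le C(J+1+\chi),\qquad\text{where }\chi=Z_*^2+\sum_jZ_{\Delta_j}^2.$$
The error at time $lt$ is a linear combination, with coefficients in $[0,1]$, of the top error and the midpoint errors (2.7) of these ancestors. It is therefore at most $C(J+1+\chi)$. Since $\mathbb Ee^{\chi/4}=2^{(J+1)/2}$, we have $\Pr(\chi>2(J+1)+t)\le e^{-t/4}$. A union bound over $l$ finishes the proof. ∎

## 3. A coupling criterion

Let $(X_j)_{j\in\mathbb Z}$ be real, centered and stationary. Put $S_n=X_1+\dots+X_n$ and $X^-=(X_j)_{j\le0}$. Call $X$ *$(K,m)$-good* if the following conditions hold.

**(G1)** $|\mathbb EX_0X_j|\le Ke^{-|j|/K}$ for all $j$, and $\sigma^2=\sum_j\mathbb EX_0X_j\ge1/K$.

**(G2)** $\mathbb E\exp\big(K^{-1}\sum_{j=1}^{3m}|X_j|\big)\le e^{Km}$.

**(G3)** There is a holomorphic function $\Psi$ on $\{|z|,|w|<1/K\}$ with $\Psi(0)=0$, $|\Psi|\le Km$ and
$$\mathbb Ee^{zS_{2m}+w(S_{3m}-S_{2m})}=e^{\Psi(z,w)}\,\mathbb Ee^{zS_m}.$$

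**(G4)** For purely imaginary $z,w$ in this bidisc,
$$\Big\|\mathbb E\big[e^{zS_{2m}+w(S_{3m}-S_{2m})}-e^{\Psi(z,w)}e^{zS_m}\,\big|\,X^-\big]\Big\|_1\le Ke^{-m/K}.$$

**Proposition 3.1.** *If $X$ is $(K,m)$-good and $m$ is large, there is a coupling of $X$ with a Brownian motion $W$, independent of $X^-$, such that*
$$\Pr\Big(\max_{j\le e^{cm}}|S_j-\sigma W(j)|>Cm\Big)\le Ce^{-cm}.$$

*Proof.* **Step 1: the comparison walk.** By (G1), $\operatorname{Var}S_n=n\sigma^2+c_0+O(e^{-cn})$ for a constant $c_0=O(1)$. Differentiating (G3) gives
$$\nabla\Psi(0)=0,\qquad\nabla^2\Psi(0)=m\sigma^2\mathrm{Id}+O(1).$$
Thus $\lambda_2=\Psi/m$ and $\lambda_1(z)=\Psi(z,z)/(2m)$ are $2K$-admissible. We use Section 2 with $\delta=\delta(2K)$. Note that
$$v:=\lambda_1''(0)=\frac{\operatorname{Var}S_{3m}-\operatorname{Var}S_m}{2m}=\sigma^2+O(e^{-cm}).\tag{3.1}$$

Let $P$ be the function $p_m$ on $\mathbb R^2$ associated with $\lambda_2$. Let $p$ be the function $p_{2m}$ on $\mathbb R$ associated with $\lambda_1$. Their Fourier transforms show that addition of the two coordinates pushes $P$ forward to $p$.

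Take pairs $(A_l,B_l)$ of density $\bar P$ and variables $G_l$ of density $\bar p$, for $l\ge1$, all independent of each other and of $X$. By (2.4), the law of $A_l+B_l$ is within $Ce^{-cm}$ of $\bar p$ in total variation. By (2.4) and (2.1),
$$\mathbb Ee^{i\theta A_l+i\theta'B_l}=e^{\Psi(i\theta,i\theta')}+O(e^{-cm})\quad\text{on }[-5\delta,5\delta]^2.\tag{3.2}$$

**Step 2: replacing one block.** Put $t_l=2ml$ and fix $N=2^J$. For $0\le r\le N$ define $Y^r\in\mathbb R^N$ by
$$Y^r_l=\begin{cases}S_{t_l}+G_l,&l\le r,\\ S_{t_r+m}+\sum_{r<i<l}(A_i+B_i)+A_l+G_l,&l>r.\end{cases}$$
We claim that, for $0\le r<N$,
$$d_{TV}\big((X^-,Y^{r+1}),(X^-,Y^r)\big)\le Ce^{-cm}.\tag{3.3}$$

For $u=(u_1,u_2)\in\mathbb R^2$, define $Y(u)$ by
$$Y_l(u)=\begin{cases}S_{t_l}+G_l,&l\le r,\\ S_{t_r}+u_1+G_{r+1},&l=r+1,\\ S_{t_r}+u_1+u_2+\sum_{r+1<i<l}(A_i+B_i)+A_l+G_l,&l\ge r+2.\end{cases}$$
Then $Y^{r+1}=Y(U)$ and $Y^r=Y(U')$, where
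$$U=(S_{t_r+2m}-S_{t_r},\ S_{t_r+3m}-S_{t_r+2m}),\qquad U'=(S_{t_r+m}-S_{t_r}+A_{r+1},\ B_{r+1}).$$
Let $\mathcal G=\sigma(X_j:j\le t_r)$, and let $\nu$ be the difference of the conditional laws of $U$ and $U'$ given $\mathcal G$. Stationarity, (G4) and (3.2) give
$$\mathbb E|\hat\nu|\le Ce^{-cm}\quad\text{on }[-5\delta,5\delta]^2.\tag{3.4}$$

Let $H$ be a measurable test function with $|H|\le1$, and put $F(u)=\mathbb E[H(X^-,Y(u))\mid\mathcal G]$. The auxiliary variables occurring in $Y(u)$ are independent of $(X,U,U')$. Hence
$$\mathbb EH(X^-,Y^{r+1})-\mathbb EH(X^-,Y^r)=\mathbb E\int F\,d\nu.$$
The vector $Y(u)$ depends on $(u_1,u_2,G_{r+1},A_{r+2})$ only through $u_1+G_{r+1}$ and $u_1+u_2+A_{r+2}$. Therefore
$$F(u)=\int\tilde H(y,a,b)\,\bar p(y-u_1)\,\bar P(a-u_1-u_2,b)\,dy\,da\,db$$
for a $\mathcal G$-measurable random function $\tilde H$ with $|\tilde H|\le1$. Define $F_0$ by the same formula with $p,P$ in place of $\bar p,\bar P$. By (2.4), $\|F-F_0\|_\infty\le Ce^{-cm}$ and $\|F_0\|_\infty\le2$.

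Fix an even Schwartz function $L$ on $\mathbb R^2$ whose Fourier transform equals 1 on $[-4\delta,4\delta]^2$ and is supported in $[-5\delta,5\delta]^2$. As a function of $u$, the product $p(y-u_1)P(a-u_1-u_2,b)$ contains only frequencies $(\alpha+\beta,\beta)$ with $|\alpha|,|\beta|\le2\delta$. So $F_0=F_0*L$ by Fubini's theorem, and
$$\Big|\int F_0\,d\nu\Big|\le2\|\nu*L\|_1.$$
Fourier inversion and (3.4) give $\mathbb E\|\nu*L\|_\infty\le Ce^{-c_1m}$ for some $c_1>0$. By (G2) and (2.3),
$$\mathbb E\int|x|\,|\nu*L(x)|\,dx\le C(1+\mathbb E|U|+\mathbb E|U'|)\le Cm.$$
Splitting the integral at $|x|=R$ gives
$$\mathbb E\|\nu*L\|_1\le CR^2e^{-c_1m}+Cm/R.$$
The choice $R=e^{c_1m/3}$ proves (3.3).

**Step 3: conclusion.** We have
$$Y^N_l=S_{t_l}+G_l,\qquad Y^0_l=\sum_{i\le l}(A_i+B_i)+S_m-B_l+G_l.$$
Use Lemma 2.3, with $t=2m$, to couple $(A_i+B_i)_{i\le N}$ with a Brownian motion $W$ independent of $X$. By (G2) and (2.3), outside an event of probability $CNe^{-cm}$,
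$$\max_{l\le N}|Y_l^0-\sqrt v\,W(t_l)|\le C(J+m).\tag{3.5}$$

By (3.3), the laws of $(X^-,Y^0)$ and $(X^-,Y^N)$ are within $CNe^{-cm}$ in total variation. Couple $Y^0$ and $Y^N$ maximally, conditionally on a common $X^-$, and glue. In the resulting coupling (3.5) holds for $Y^N$, outside an event of probability $CNe^{-cm}$. The joint law of $(X^-,W)$ is unchanged, so they remain independent.

By (G2), (2.3), (3.1) and Gaussian tail bounds, each of the following is at most $Cm$ outside a further event of probability $CNe^{-cm}$:

- all the variables $|G_l|$ with $l\le N$;
- the oscillations of $S$ and $W$ on all the intervals $[t_{l-1},t_l]$ with $l\le N$;
- the quantity $|\sqrt v-\sigma|\max_{t\le t_N}|W(t)|$.

Choose for $N$ a power of 2 comparable to $e^{cm/2}$. Then $J\le Cm$, and the proposition follows. ∎

## 4. Proof of Theorem 2

### 4.1. An expansion that implies (G3) and (G4)

In this section, intervals are finite nonempty intervals of $\mathbb Z$.

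**Lemma 4.1.** *For each $b\in(0,1]$ there is $\varepsilon(b)>0$ with the following property. Let $X_j$ be a stationary function of $\xi_{j-q},\dots,\xi_{j+q}$, where $q\ge1$. Suppose that, for all finitely supported $\mathbf z=(z_j)$ with $|z_j|<\delta$,*
$$\exp\Big(\sum_jz_jX_j\Big)=\sum_{\mathcal P}\prod_{J\in\mathcal P}V_J(\mathbf z),\tag{4.1}$$
*where $\mathcal P$ runs over finite families of pairwise disjoint intervals. Assume that:*

- *$V_J$ depends only on $(\xi_j,z_j)_{j\in J}$, and vanishes unless $J\subset\operatorname{supp}\mathbf z+[-q,q]$;*
- *$w_J=\mathbb EV_J$ is holomorphic in $\mathbf z$, and $\mathbb E|V_J|\le\varepsilon(b)e^{-4b|J|}$.*

*Then (G3) and (G4) hold for all $m\ge4q$, with $K$ depending only on $b$ and $\delta$.*

*Proof.* Put $\eta=b/100$, and choose $\varepsilon=\varepsilon(b)$ with $\varepsilon\sum_{l\ge1}(l+2)e^{-2bl}\le\eta/2$. Let $Z_r(\mathbf z)=\sum_{\mathcal P}\prod_{J\in\mathcal P} w_J$, summed over families contained in $[r,\infty)$. Then $Z_r=1$ for large $r$, and
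$$Z_r=Z_{r+1}+\sum_{l\ge1}w_{[r,r+l)}Z_{r+l}.$$
Downward induction gives $Z_r=\exp\sum_{j\ge r}\ell_j$, where the functions
$$\ell_r=\log\Big(1+\sum_{l\ge1}w_{[r,r+l)}\,e^{-\ell_{r+1}-\dots-\ell_{r+l-1}}\Big)\tag{4.2}$$
are holomorphic and satisfy $|\ell_r|\le\eta$. Indeed, the sum inside the logarithm has modulus at most $\eta/2$.

Let $\mathbf z$ equal $z$ on $[1,2m]$, $w$ on $(2m,3m]$, and 0 elsewhere. Let $\mathbf z'$ equal $z$ on $[1,m]$ and 0 elsewhere. We claim that
$$|\ell_r(\mathbf z)-\ell_r(\mathbf z')|\le e^{-b(m-r)}.\tag{4.3}$$
This is trivial for $r\ge m$. For $r<m$ we use downward induction in (4.2).

- If $r+l-1\le m$, the two weights $w_{[r,r+l)}$ coincide. The $l$-th terms then differ by at most $\varepsilon e^{-3bl}\,l\,e^{bl}e^{-b(m-r)}$.
- Otherwise, they differ by at most $2\varepsilon e^{-3bl}\le2\varepsilon e^{-2bl}e^{-b(m-r)}$.

Since $\log(1+x)$ is 2-Lipschitz on $|x|\le1/2$, (4.3) follows.

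Put $\Psi=\sum_r(\ell_r(\mathbf z)-\ell_r(\mathbf z'))$. At most $3m+2q\le5m$ sites contribute. Thus $|\Psi|\le10\eta m$, and $|Z_r|\le e^{5\eta m}$ for both $\mathbf z$ and $\mathbf z'$. Taking expectations in (4.1) proves (G3). For $r\le m/2$, (4.3) gives
$$|Z_r(\mathbf z)-e^\Psi Z_r(\mathbf z')|=|Z_r(\mathbf z)|\,\Big|1-e^{\sum_{j<r}(\ell_j(\mathbf z)-\ell_j(\mathbf z'))}\Big|\le Ce^{5\eta m-bm/2}.\tag{4.4}$$

Now let $H$ be a function of $X^-$ with $|H|\le1$. It depends only on $(\xi_j)_{j\le q}$. In (4.1), separate the intervals meeting $(-\infty,q]$, and let $r>q$ be the first site they do not cover. The remaining intervals form an arbitrary family in $[r,\infty)$. By independence,
$$\mathbb E\big[He^{\sum z_jX_j}\big]=\sum_{r>q}a_r(\mathbf z)Z_r(\mathbf z),$$
where $a_r$ depends on $\mathbf z$ only through $(z_j)_{j<r}$. The separated intervals have distinct left endpoints in $[1-q,q]$ and total length at least $r-q-1$. Hence
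$$|a_r|\le e^{-b(r-q-1)}\Big(1+\varepsilon\sum_le^{-3bl}\Big)^{2q}\le e^{-b(r-q-1)+\eta m}.$$

Subtract $e^\Psi$ times the same identity for $\mathbf z'$. For $r\le m/2$ the coefficients $a_r$ agree, and by (4.4) these terms contribute at most $Ce^{6\eta m-bm/2}$. Since $q\le m/4$, the terms with $r>m/2$ contribute at most $Ce^{16\eta m-bm/4}$. Both bounds are exponentially small. Taking the supremum over $H$ proves (G4). ∎

### 4.2. Truncation

Assume (1.1). Constants may now depend on the process, but not on $q$ or $m$. By interpolation,
$$\|X_0-X_{0,n}\|_4\le Ce^{-cn}.\tag{4.5}$$
The variables $X_{0,n}$ and $X_{j,n}$ are independent for $|j|>2n$. So the covariances of $X$ and of $X^{(q)}=(X_{j,q})_j$ at lag $j$ are $O(e^{-c|j|})$, uniformly in $q$. They also differ by $O(e^{-cq})$. Thus the asymptotic variance of $X^{(q)}$ satisfies
$$\sigma_q^2=\sigma^2+O(e^{-cq}),\tag{4.6}$$
and $X^{(q)}$ satisfies (G1) uniformly for large $q$.

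### 4.3. The bounded case

**Lemma 4.2.** *If $|X_0|\le M$, there is $K$ such that $X^{(q)}$ is $(K,m)$-good for all large $q$ and all $m\ge4q$.*

*Proof.* Condition (G2) is clear, so it remains to construct (4.1). Put $X_{j,-1}=0$. For $I=[j-n,j+n]$ with $0\le n\le q$, put
$$u_I=e^{z_jX_{j,n}}-e^{z_jX_{j,n-1}}.$$
For $|z_j|<\delta\le1$, boundedness and (1.1) give
$$|u_I|\le\tau^2,\qquad\mathbb E|u_I|\le\tau^2e^{-\gamma|I|/2},\qquad\text{where }\tau^2=C\delta.$$

Expand the product
$$\prod_je^{z_jX_{j,q}}=\prod_j\Big(1+\sum_{n=0}^qu_{[j-n,j+n]}\Big).$$
In each term, every site selects at most one interval centered at it. Group the terms according to the family $\mathcal M$ of selected intervals that are maximal for inclusion. This family is an antichain.

Given $\mathcal M$, a site $j$ that is not the center of a member of $\mathcal M$ may select nothing, or any interval centered at $j$ and contained in a member of $\mathcal M$. The sum over these choices telescopes to $e^{z_jX_{j,n_j}}$. Here $n_j$ is the largest allowed radius, or $-1$ if there is none.

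Split $\mathcal M$ into the connected components of its intersection graph. This gives (4.1) with
$$V_J=\sum_{\mathcal M}\ \prod_{I\in\mathcal M}u_I\prod_{j\in J\text{ not a center}}e^{z_jX_{j,n_j}},$$
where the sum is over connected antichains with union $J$. The dependence, support and holomorphy conditions are immediate.

Let $l=|J|$. An antichain is determined by its sets of left and right endpoints. So at most $\binom lr^2$ of these antichains have $r$ members. In a minimal subcover of $J$, ordered from left to right, the odd-numbered intervals are pairwise disjoint, and so are the even-numbered ones. One of these two families has total length at least $l/2$. Use independence on that family and the uniform bounds on all other factors. This gives
$$\mathbb E|V_J|\le e^{\delta Ml-\gamma l/4}\sum_{r\ge1}\binom lr^2\tau^{2r}\le\tau^2l^2e^{(2\tau+\delta M-\gamma/4)l}.$$
For $b=\min(1,\gamma/32)$ and $\delta$ small, this is at most $\varepsilon(b)e^{-4bl}$. Apply Lemma 4.1. ∎

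### 4.4. The unbounded case

We first show that
$$\mathbb E\exp\Big(\frac a{6q}\Big|\sum_{j=1}^lX_{j,q}\Big|\Big)\le C\qquad\text{for }l\le q^2.\tag{4.7}$$
Let $R=q^{-1}\sum_{j=1}^lX_{j,q}$ with $l\le q$. Convexity gives $\mathbb Ee^{a|R|}\le\mathbb Ee^{a|X_0|}$. Splitting into residue classes modulo $2n+1$, each of which consists of independent centered variables, gives
$$\Big\|\sum_{j\le l}(X_{j,n}-X_{j,n-1})\Big\|_4\le C\sqrt{(2n+1)l}\;\|X_{0,n}-X_{0,n-1}\|_4 .$$
Summing over $n$ and using (4.5), we get $\|R\|_4\le Cq^{-1/2}$. So, for $|s|\le a/2$, the Cauchy–Schwarz inequality gives
$$\mathbb Ee^{sR}\le1+s^2\,\mathbb E[R^2e^{|sR|}]\le1+C/q.$$
A sum of at most $q^2$ consecutive terms splits into at most $q$ such pieces, all but the last of length $q$. Pieces whose indices are congruent modulo 3 are independent. Hölder's inequality over the three classes proves (4.7).

Now put
$$\hat X_i=q^{-1}\sum_{(i-1)q^2<j\le iq^2}X_{j,q}.$$
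This sequence has asymptotic variance $\sigma_q^2$. Moreover, $\hat X_i$ is a function of $\hat\xi_{i-1},\hat\xi_i,\hat\xi_{i+1}$, where the $\hat\xi_i$ are the corresponding i.i.d. blocks of $\xi$.

**Lemma 4.3.** *There is $K$ such that $\hat X$ is $(K,m)$-good for all large $q$ and all $m\ge4$.*

*Proof.* Conditions (G1) and (G2) follow from (4.6), (4.7) and Hölder's inequality over residue classes modulo 3.

Put $u_j=e^{z_j\hat X_j}-1$. By (4.7), $\|u_j\|_3\le C\delta$ when $|z_j|<\delta$ and $\delta$ is small. Expanding $\prod(1+u_j)$ gives (4.1) with
$$V_J=\sum_A\prod_{j\in A}u_j.$$
Here $A$ runs over the sets for which the intervals $[j-1,j+1]$, $j\in A$, form a connected family with union $J$. Such a set has $|A|\ge|J|/3$, and Hölder's inequality gives $\mathbb E\prod_{j\in A}|u_j|\le(C\delta)^{|A|}$. So, for small $\delta$,
$$\mathbb E|V_J|\le2^{|J|}(C\delta)^{|J|/3}\le\varepsilon(1)e^{-4|J|}.$$
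Apply Lemma 4.1 with dependence range 1. ∎

### 4.5. End of the proof

Put $\beta=1$ in the bounded case and $\beta=2$ otherwise. For large $n$, take $q=q(n)=\lceil C_1\log n\rceil$ and $m=4q$, with $C_1$ a large constant. Then $\sum_{j\le n}\mathbb E|X_j-X_{j,q}|\le1/n$. We claim that there is a coupling with
$$\Pr\Big(\max_{l\le n}\Big|\sum_{j\le l}X_{j,q}-\sigma W(l)\Big|>C\log^\beta n\Big)\le C/n.\tag{4.8}$$

In the bounded case, apply Proposition 3.1 to $X^{(q)}$. In the unbounded case, apply it to $\hat X$ to obtain $\hat W$, and put $W(t)=q\hat W(t/q^2)$. The error at multiples of $q^2$ is then at most $Cqm$. Between these times, (4.7) and Gaussian tails bound the oscillations by $Cq\log n$, outside an event of probability $C/n$. In both cases (4.6) allows us to replace $\sigma_q$ by $\sigma$. This proves (4.8).

Let $n_i=2^{2^i}$, $q_i=q(n_{i+1})$ and $D_i=(n_i+q_i,\,n_{i+1}-q_i]$, for large $i$. The vectors $(X_{j,q_i})_{j\in D_i}$ are independent. Realize (4.8) on each $D_i$ using that vector and a fresh uniform variable. The resulting Brownian pieces are independent. Fill the gaps with further independent pieces to obtain one Brownian motion $W$.

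The gaps in $(n_i,n_{i+1}]$ have length $O(2^i)$. In the bounded case $X_j=O(1)$, and in general $X_j=O(\log j)$ a.s. By Borel–Cantelli, the oscillation of $S_l-\sigma W(l)$ on $[n_i,n_{i+1}]$ is therefore a.s. $O(2^{i\beta})$. Summing over the $i$ with $n_i\le n$ gives $O(\log^\beta n)$. This proves Theorem 2. ∎

## 5. Proof of Theorem 1

We use the following known facts.

**(F1)** [Du, Theorem A.] There is a measurable map $\omega$ from the one-sided uniform Bernoulli shift on $d^k$ symbols to $\mathbb P^k$. It sends the Bernoulli measure to $\mu$ and intertwines the shift with $f$. There are maps $z_n$, depending only on the symbols $0,\dots,n$, such that $\operatorname{dist}(\omega,z_n)\le Ce^{-cn}$ outside a set of measure $Ce^{-cn}$. In particular, $\mathbb E\operatorname{dist}(\omega,z_n)\le Ce^{-cn}$.

**(F2)** [Du, §2.1; DS.] The $r$-neighbourhood of a proper algebraic set has $\mu$-measure at most $Cr^c$. If $f$ is injective on $B$, then $\mu(f(B))=d^k\mu(B)$. The support of $\mu$ contains a repelling periodic point (Briend–Duval; see [DS]).

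**(F3)** The measure $\mu$ is a Monge–Ampère measure with Hölder potential. Hence, for each quasi-p.s.h. $u$, we have $e^{a|u|}\in L^1(\mu)$ for some $a>0$ [DNS]. Moreover, by [DN, Lemma 3.3 and Proposition 3.6], there are $C,\alpha>0$ such that all $\omega_{FS}$-p.s.h. functions $u,u'$ satisfy
$$\|u-u'\|_{L^1(\mu)}\le C\max\big(\|u-u'\|_{L^1(\mathrm{Leb})},\|u-u'\|^\alpha_{L^1(\mathrm{Leb})}\big).$$

### The inclusions

Let $\psi\in\mathcal U$. It is bounded above, and (F2) gives $\mu(\psi<-t)\le Ce^{-ct}$. The function $\psi_\varepsilon=\log\max(e^\psi,\varepsilon)$ has Hölder seminorm $O(1/\varepsilon)$, and $\|\psi-\psi_\varepsilon\|_{L^1(\mu)}\le C\varepsilon^c$. So $\psi\in\mathcal A$.

Let $u$ be $\omega_{FS}$-p.s.h. Average $u\circ g$ over $g\in U(k+1)$ against a smooth approximate identity of scale $\varepsilon$. The result $u_\varepsilon$ is $\omega_{FS}$-p.s.h. and has Lipschitz constant at most $C\varepsilon^{-C}$. Since $u\in W^{1,1}$, we have $\|u-u_\varepsilon\|_{L^1(\mathrm{Leb})}\le C\varepsilon$. By (F3), $u\in\mathcal A$. By linearity, $\mathcal A$ contains all d.s.h. functions.

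### Parts (a) and (b)

For $\psi\in\mathcal A$, (F1) and Jensen's inequality give
$$\mathbb E|\psi\circ\omega-\psi_\varepsilon\circ z_n|\le C\varepsilon^\alpha+C\varepsilon^{-C}e^{-chn}.$$
Take $\varepsilon=e^{-c'n}$ with $c'$ small. The $L^1$ error of a conditional expectation is at most twice that of any approximant measurable for the same $\sigma$-field. So $X_0=\psi\circ\omega$ satisfies (1.1). The covariance estimate of §4.2 shows that $\sigma$ exists, and Theorem 2 gives (a) and (b).

### Part (c)

We use the classical Erdős–Rényi argument on short increments. Let $n=2^i$ and $l=\lfloor\varepsilon\log n\rfloor$. The interval $[n,2n]$ contains $\lfloor n/l\rfloor$ disjoint windows of length $l$. On each, independently, the increment of $W$ exceeds $\sqrt{l\log n}$ with probability $\bar\Phi(\sqrt{\log n})$, which is at least $n^{-2/3}$ for large $n$. By Borel–Cantelli, a.s. some window has such an increment for all large $i$. Then
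$$2\max_{n\le j\le2n}|S_j\psi-\sigma W(j)|\ge\big(\sigma\sqrt\varepsilon-\varepsilon\|\psi\|_\infty-o(1)\big)\log n.$$
Choosing $\varepsilon$ small proves (c).

### Part (d)

Let $a\in\operatorname{supp}\mu$ be a repelling point of period $p$. Iterate the contracting local inverse of $f^p$ at $a$ and use (F2). For small $r$ this gives
$$r^C\le\mu(B(a,r))\le Cr^c.\tag{5.1}$$
Choose smooth functions $\varphi_r$ with $1_{B(a,r/2)}\le\varphi_r\le1_{B(a,r)}$ and Lipschitz constant $O(1/r)$. For $j\ge1$, the variable $\varphi_r\circ z_{j-1}$ is independent of $\varphi_r\circ f^j\circ\omega$. So (F1) gives
$$|\operatorname{Cov}(\varphi_r,\varphi_r\circ f^j)|\le Cr^{-1}e^{-cj}.\tag{5.2}$$

*Choice of the observable.* Since $\varphi_r\ge0$, each covariance is at least $-(\int\varphi_r\,d\mu)^2$. For every $J$, the asymptotic variance of $\varphi_r$ is therefore at least
$$\int\varphi_r^2\,d\mu-(2J+1)\Big(\int\varphi_r\,d\mu\Big)^2-Cr^{-1}e^{-cJ}.$$
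By (5.1) and Cauchy–Schwarz, $(\int\varphi_r)^2\le Cr^c\int\varphi_r^2$ and $\int\varphi_r^2\ge(r/2)^C$. Take $J$ to be a large multiple of $|\log r|$. The variance is then positive for some small $r=r_0$.

Put
$$u(x)=\log\frac{\|x\wedge a\|}{\|x\|\,\|a\|}.$$
This is the logarithm of the chordal distance to $a$, and it is quasi-p.s.h. The asymptotic standard deviation is a seminorm, so it is positive for at least one of $u$ and $u+\varphi_{r_0}$. Center that function and call it $\psi$. Then $\psi$ is quasi-p.s.h., belongs to $\mathcal U$, and satisfies $\psi=\log\operatorname{dist}(\cdot,a)+O(1)$.

*Long visits near $a$.* Let $n=2^i$ and $r=n^{-\varepsilon}$, with $\varepsilon$ small. By (5.1) and (5.2), the sum $\sum_{n\le j<2n}\varphi_r\circ f^j$ has mean at least $n(r/2)^C$ and variance at most $Cn/r$. By Chebyshev's inequality, it vanishes with probability $O(n^{-1/2})$. So, for a.e. $x$ and all large $i$, some $j\in[n,2n)$ satisfies $f^j(x)\in B(a,r)$.

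Since $f^p$ is Lipschitz and fixes $a$, we have $f^{j+pl}(x)\in B(a,\sqrt r)$ for $0\le l<L:=\lfloor c\log n\rfloor$. As $\psi$ is bounded above,
$$S_{j+pL}\psi(x)-S_j\psi(x)\le L\big(\tfrac12\log r+C\big)\le-c\log^2n.$$
On the other hand, Brownian increments over windows of length $O(\log n)$ in $[0,3n]$ are a.s. $O(\log n)$. Both statements hold almost surely under any coupling, and together they prove (d). ∎

## 6. Proof of Theorem 3

On the natural extension put $X_j=\psi\circ T^{-j}$. Then $X^-$ is a function of the present point $x$. Given $x$, the conditional expectations of $e^{zS_{2m}+w(S_{3m}-S_{2m})}$ and $e^{zS_m}$ are $\mathcal L_z^{2m}\mathcal L_w^m1(x)$ and $\mathcal L_z^m1(x)$.

Since $\mathcal L\psi=\partial_z\mathcal L_z1|_{z=0}\in\mathcal B$, the spectral gap gives (G1). Boundedness gives (G2).

As in the Nagaev–Guivarc'h method [HH], analytic perturbation theory gives, uniformly for small $z$,
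$$\mathcal L_z^n=e^{n\Lambda(z)}\big(\Pi_z+O(e^{-cn})\big).$$
Here $\Lambda$ and the rank-one projections $\Pi_z$ are holomorphic, with $\Lambda(0)=0$ and $\Pi_0g=\int g\,d\nu$. Write $\Pi_z\Pi_w1=\kappa(z,w)\Pi_z1$. On a small bidisc, both $\kappa$ and $\int\Pi_z1\,d\nu$ are close to 1, and
$$\mathcal L_z^{2m}\mathcal L_w^m1=e^{2m\Lambda(z)+m\Lambda(w)}\big(\kappa\,\Pi_z1+O(e^{-cm})\big),\qquad\mathcal L_z^m1=e^{m\Lambda(z)}\big(\Pi_z1+O(e^{-cm})\big).$$
The ratio of their integrals is $e^{m\Lambda(z)+m\Lambda(w)}(\kappa+O(e^{-cm}))$. This proves (G3) for large $m$. Since $|\int\mathcal L_{i\theta}^n1\,d\nu|\le1$, we have $\operatorname{Re}\Lambda(i\theta)\le0$. The same two expansions then give (G4). So $X$ is $(K,m)$-good for a fixed $K$ and all large $m$.

Let $n_i=2^{2^i}$. Apply Proposition 3.1, with $m=\lceil C\log n_{i+1}\rceil$, to the sequence read backwards from time $n_{i+1}$. After reversing time, we obtain a Brownian piece on $[n_i,n_{i+1}]$ with error $O(2^i)$ outside an event of summable probability. This piece is independent of $(\psi\circ T^l)_{l\ge n_{i+1}}$.

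Realize the piece as a function of $(\psi\circ T^l)_{l\ge n_i}$ and a fresh uniform variable. It is then independent of the family of all later pieces, so the pieces concatenate to a Brownian motion. Borel–Cantelli and summation over $i$ give the rate $O(\log n)$. ∎

## References

[BD] F. Bianchi, T.-C. Dinh, *Equilibrium states of endomorphisms of $\mathbb P^k$: spectral stability and limit theorems*, Geom. Funct. Anal. 34 (2024). Numbering as in arXiv:2204.02856.

[BLW] I. Berkes, W. Liu, W. B. Wu, *Komlós–Major–Tusnády approximation under dependence*, Ann. Probab. 42 (2014).

[CDKM] C. Cuny, J. Dedecker, A. Korepanov, F. Merlevède, *Rates in almost sure invariance principle for quickly mixing dynamical systems*, arXiv:1811.09094.

[CDM] C. Cuny, J. Dedecker, F. Merlevède, *Strong approximations for a class of dependent random variables with semi exponential tails*, arXiv:2305.13001.

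[DN] T.-C. Dinh, V.-A. Nguyên, *Characterization of Monge–Ampère measures with Hölder continuous potentials*, J. Funct. Anal. 266 (2014), arXiv:1204.4883.

[DNS] T.-C. Dinh, V.-A. Nguyên, N. Sibony, *Exponential estimates for plurisubharmonic functions and stochastic dynamics*, J. Differential Geom. 84 (2010).

[DS] T.-C. Dinh, N. Sibony, *Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings*, arXiv:0810.0811.

[Du] C. Dupont, *Bernoulli coding map and almost sure invariance principle for endomorphisms of $\mathbb P^k$*, Probab. Theory Related Fields 146 (2010), arXiv:0712.0521.

[G] S. Gouëzel, *Almost sure invariance principle for dynamical systems by spectral methods*, Ann. Probab. 38 (2010).

[HH] H. Hennion, L. Hervé, *Limit theorems for Markov chains and stochastic properties of dynamical systems by quasi-compactness*, Lecture Notes in Math. 1766 (2001).

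[KMT] J. Komlós, P. Major, G. Tusnády, *An approximation of partial sums of independent RV's, and the sample DF*, I and II, Z. Wahrsch. Verw. Gebiete 32 (1975) and 34 (1976).

[KP] R. Kotecký, D. Preiss, *Cluster expansion for abstract polymer models*, Comm. Math. Phys. 103 (1986).

[MR] F. Merlevède, E. Rio, *Strong approximation for additive functionals of geometrically ergodic Markov chains*, Electron. J. Probab. 20 (2015).
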